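\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\pd}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
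\DeclareMathOperator{\pv}{p.v.}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Minimal embeddings in almost round ellipsoids]{Minimal embeddings of
hyperbolic and Einstein manifolds in almost round ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which closed manifolds of dimension $n\geq3$ occur as minimal
submanifolds of an ellipsoid. We prove that a manifold with a nondegenerate
Einstein metric $g_0$ embeds minimally in ellipsoids whose aspect ratio is
arbitrarily close to~$1$, and that the induced metric can be taken arbitrarily
close to $g_0$ in any $C^m$ norm. In particular, every closed hyperbolic
manifold of dimension $n\geq3$ is a minimal submanifold of an almost round
ellipsoid, with sectional curvature as close to $-1$ as desired.
\end{abstract}
\maketitle

\section{Introduction}\label{S.intro}

Let $M$ be a closed connected manifold of dimension $n\geq3$. By an
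\emph{ellipsoid} we mean a hypersurface
\[
\Big\{x\in\RR^N:\ \sum_{j=1}^N x_j^2/\ell_j^2=1\Big\}
\]
with the metric induced by the Euclidean metric $g_{\mathrm E}$. Its
\emph{aspect ratio} is $\max\ell_j/\min\ell_j$. An immersion $x$ of $M$ in the
ellipsoid, with induced metric $g$, is minimal exactly when $\Delta_gx$ is
normal to the ellipsoid, that is, when
\[
\Delta_g x_j=-\rho\,\ell_j^{-2}x_j\,,\qquad 1\leq j\leq N\,,
\]
for some function $\rho$. The coordinates are then eigenfunctions of a Laplacian
with density. For the round sphere this goes back to Takahashi~\cite{Ta}.

It is a basic problem to decide which manifolds, and which geometries, arise in
this way. For surfaces a great deal is known. Every closed surface other than the
projective plane immerses minimally in the round $3$-sphere~\cite{La}, and
every compact Riemann surface does so conformally in the
$4$-sphere~\cite{Br82}. Branched minimal immersions in ellipsoids are obtained on
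all closed orientable surfaces by optimizing combinations of
eigenvalues~\cite{Pe}. No minimal surface in a sphere has constant negative
curvature~\cite{Br85}, and Yau asked whether a closed one can be negatively
curved at all~\cite[Problem 101]{Ya}. After Song~\cite{So1} found examples that
are almost hyperbolic on average, this was answered affirmatively
in~\cite{ALRT} for spheres of large dimension, and in~\cite{Ca} for the
$4$-sphere.

The situation is very different when $n\geq3$. Minimal immersions are still
tied to critical points of eigenvalue functionals~\cite{KM,PT}, but the first
eigenvalue is unbounded among metrics of unit volume~\cite{CD}, and the tools
of conformal geometry are lost. The known examples come mostly from
symmetry~\cite{HL}, complex geometry or gluing. Negatively curved locally symmetric
manifolds are related to equivariant minimal submanifolds of Hilbert spheres
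(see~\cite{So2}). However, we are not aware of any construction in the literature
of a minimal immersion of a closed hyperbolic manifold of dimension $n\geq3$ in a
finite-dimensional sphere or ellipsoid.

We solve this problem for ellipsoids, which can moreover be taken almost round.
The natural setting is that of Einstein metrics. A metric $g_0$ with
$\Ric_{g_0}=\ka g_0$ is \emph{nondegenerate} if the only smooth symmetric tensors
in the kernel of the linearization of $g\mapsto\Ric_g-\ka g$ at $g_0$ are the
Lie derivatives of~$g_0$.

\begin{theorem}\label{T.main}
Let $g_0$ be a nondegenerate Einstein metric on a closed manifold $M$ of
dimension $n\geq3$. For any $\ep>0$ and any positive integer $m$, there is a smooth
minimal embedding of $M$ in an ellipsoid of aspect ratio less than $1+\ep$
whose induced metric $g$ satisfies $\|g-g_0\|_{C^m}<\ep$.
\end{theorem}

The coordinates of the embedding are all the eigenfunctions of
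$-h^2\rho^{-1}\Delta_g$ with eigenvalue in a window inside $(1,1+\ep)$, suitably
weighted, where $h$ is a small parameter. Maps of this kind are almost isometric
for any metric, as was shown for the heat kernel by B\'erard, Besson and
Gallot~\cite{BBG}. Wang and Zhu~\cite{WZ} perturbed the heat kernel map to an exact
isometry, whose coordinates are no longer eigenfunctions. Minimality needs both
properties, so we perturb the metric and the density instead. The equations to be
solved are those of the critical points of a spectral sum. At wavelengths much
longer than~$h$ they reduce to the Einstein equation, by the mechanism familiar
from the spectral action~\cite{CC}. The main point is to show that their
linearization does not degenerate at wavelengths of order $h$ either, however
narrow the window is. We reduce this to two inequalities for the Hilbert transform
of the weights $(1-\zeta^2)^{(d-3)/2}$.

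The overall scheme (a formal solution to all orders, a polynomial bound for the
inverse of the linearization, and a fixed point argument) is modeled on
Donaldson's construction of balanced projective embeddings near a K\"ahler metric
of constant scalar curvature~\cite{Do}. That eigenfunction embeddings should play
a similar role in Riemannian geometry was suggested by Potash~\cite{Po}. The use
of a density as an independent unknown follows~\cite{KM,PT}.

Combining Theorem~\ref{T.main} with Koiso's rigidity theorems~\cite{Ko}, we obtain
the following. Notice that there is no need to pass to a finite cover.

\begin{theorem}\label{T.hyp}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq3$ and let $\ep>0$.
Then $M$ embeds minimally in an ellipsoid of aspect ratio less than $1+\ep$, in
such a way that all its sectional curvatures lie in $(-1-\ep,-1+\ep)$. More
generally, the conclusion of Theorem~\ref{T.main} holds for every Einstein metric
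of negative sectional curvature, and for every locally symmetric Einstein metric of
noncompact type without two-dimensional local factors.
\end{theorem}

This applies, for instance, to the negatively curved Einstein $4$-manifolds
of~\cite{FP}, which admit no locally symmetric metric. Let us also say what we do
not prove. We do not reach aspect ratio exactly~$1$, and we say nothing about
manifolds without Einstein metrics. The latter restriction is inherent to the
construction, since its smooth limits are necessarily Einstein
(Corollary~\ref{C.converse}). Theorem~\ref{T.main} is proved in
Section~\ref{S.proof}, up to several auxiliary results whose proofs occupy
Sections~\ref{S.exp}--\ref{S.inverse}. Theorem~\ref{T.hyp} is proved in
Section~\ref{S.hyp}.

\section{Proof of the main theorem}\label{S.proof}

The proof has five steps. In Step~1 we reduce the theorem to finding a critical
point of a spectral functional, and expand its equations in powers of $h$
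(Lemma~\ref{L.exp}). In Step~2 we fix the gauge and solve the equations up to an
arbitrarily high power of $h$. In Step~3 we compute the semiclassical symbol of the
linearized equations and show that it is invertible off the zero section
(Lemma~\ref{L.invertible}). This is combined in Step~4 with the nondegeneracy of
$g_0$ to bound the inverse of the linearization. In Step~5 we obtain an exact
solution and check that it defines an embedding.

Constants never depend on $h$. The spaces $H^s$ are the usual Sobolev spaces of
$(M,g_0)$, normed with powers of $1+\nabla^*\nabla$, and $\|\cdot\|$ is the
$L^2$~norm. We write $\Psi^j$ for the semiclassical pseudodifferential operators whose
symbols are bounded in the Kohn--Nirenberg class $S^j$. Operators in $\Psi^0$ are
uniformly bounded on each $H^s$. We use the functional calculus in the following
standard form~\cite{HR,DS,Zw}. Let $H$ be $h^2$ times a self-adjoint operator of
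Laplace type with smooth coefficients. If $q\in S^{-1}(\RR)$, then
$q(H)\in\Psi^{-2}$, its principal symbol is $q$ evaluated at that of $H$, and each
of its seminorms is controlled by finitely many seminorms of $q$. If
$q\in C_c^\infty(\RR)$, then $q(H)\in\Psi^{-\infty}$, and its symbol has an
expansion in powers of $h$ whose terms depend locally on the coefficients of~$H$.
All this is uniform when the coefficients range over a bounded, uniformly
elliptic set.

\subsubsection*{Step 1: A variational problem for eigenfunctions}
Fix a nonnegative function $c\in C_c^\infty((1,1+\ep))$ with
\begin{equation}\label{norm}
\int_{\RR^n}c(|\xi|^2)\,|\xi|^2\,d\xi=n\,,\qquad\text{and set}\qquad
b:=\frac16\int_{\RR^n}c(|\xi|^2)\,d\xi>0\,.
\end{equation}
A \emph{pair} $p=(g,\rho)$ consists of a metric and a positive function on $M$. Let
$\la_j$ be the eigenvalues of
\[
H:=-h^2\rho^{-1}\Delta_g\,,
\]
and let $u_j$ be corresponding real eigenfunctions, orthonormal in
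$L^2(\rho\,dV_g)$. We put
\[
P:=(2\pi h)^n h^2\sum_j c(\la_j)\,du_j\otimes du_j\,,\qquad
W:=(2\pi h)^n\sum_j\la_jc(\la_j)\,u_j^2\,.
\]
Given a constant $\alpha>0$, we say that $p$ is \emph{critical} if
\begin{equation}\label{crit}
P=\alpha g\,,\qquad W=n\,.
\end{equation}
Suppose that this holds, and consider the map $x:M\to\RR^N$ with components
\begin{equation}\label{x}
x_j:=(2\pi h)^{n/2}c(\la_j)^{1/2}u_j\,,
\end{equation}
where $j$ runs over the finitely many indices with $c(\la_j)>0$. Then
\[
x^*g_{\mathrm E}=\alpha h^{-2}g\,,\qquad \sum_j\la_jx_j^2=n\,,\qquad
\Delta_gx_j=-h^{-2}\rho\la_jx_j\,.
\]
Hence $h\alpha^{-1/2}x$ is a minimal immersion, with induced metric $g$, in an
ellipsoid of aspect ratio less than $(1+\ep)^{1/2}$. Our task is to find critical
pairs near $(g_0,1)$.

Let $F(\la):=-\int_\la^\infty c$ and
\[
\cL(p):=(2\pi h)^n\Tr F(H)+\int_M\big(n\rho-(n-2)\alpha\big)\,dV_g\,.
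\]
Under a variation $(\dot g,\dot\rho)=(k,\si)$, the first variation of a simple
eigenvalue is
\[
\dot\la_j=\int_M\Big(-h^2\lan du_j\otimes du_j,k\ran
+\tfrac12\big(h^2|du_j|^2-\la_j\rho u_j^2\big)\tr k-\la_j\si u_j^2\Big)\,dV_g\,.
\]
For a multiple eigenvalue, the same formula holds after summing over the eigenspace.
Since $F'=c$, it follows that
\begin{equation}\label{first}
\dot\cL=\int_M\big(\lan E,k\ran+e\si\big)\,dV_g\,,
\end{equation}
where
\begin{equation}\label{Ee}
E:=-(P-\alpha g)+\tfrac12\tr_g(P-\alpha g)\,g-\tfrac12\rho\,(W-n)\,g\,,\qquad
e:=n-W\,.
\end{equation}
As $n\neq2$, the pair is critical if and only if $E=0$ and $e=0$. The
functional $\cL$ is invariant under diffeomorphisms, so for every vector field~$Y$
\begin{equation}\label{bianchi}
\int_M\big(\lan E,L_Yg\ran+e\,Y\rho\big)\,dV_g=0\,.
\end{equation}

The behavior of these equations as $h\to0$ is described in terms of
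\[
U(\rho):=-2\rho^{n/2}+n\rho-(n-2)\,,\qquad
\cG(g):=\Ric_g-\tfrac12\Scal_g\,g+\tfrac12(n-2)\ka\,g\,.
\]
Note that $U(1)=U'(1)=0$ and $U''(1)=-n(n-2)/2\neq0$. The tensor $\cG(g)$ is
obtained from $\Ric_g-\ka g$ by an invertible algebraic operation. The next
lemma is proved in Section~\ref{S.exp}.

\begin{lemma}\label{L.exp}
Let $\alpha=1-b\ka h^2$. For smooth pairs there are asymptotic expansions in
$C^\infty$
\[
E\sim\tfrac12U(\rho)\,g+\sum_{j\geq1}h^{2j}E_j(g,\rho)\,,\qquad
e\sim U'(\rho)+\sum_{j\geq1}h^{2j}e_j(g,\rho)\,,
\]
uniformly for $(p,\ka)$ in compact sets. Here $E_j,e_j$ are nonlinear differential
operators, $E_1,e_1$ have order two, and $E_1(g,1)=b\,\cG(g)$.
\end{lemma}

This already explains the hypothesis of Theorem~\ref{T.main}.

\begin{corollary}\label{C.converse}
Suppose that, along a sequence $h\to0$, there are smooth critical pairs
$(g_h,\rho_h)$, with constants $\alpha_h$, that converge in $C^\infty$ to a pair
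$(g,\rho)$. Then $\rho=1$ and $g$ is Einstein.
\end{corollary}

\begin{proof}
The equation $e=0$ gives $\rho_h=1+O(h^2)$ in $C^\infty$, so
$U(\rho_h)=O(h^4)$. The tensor $E$ depends on $\alpha$ only through the term
$-\frac12(n-2)\alpha g$. Thus $E=0$ gives $\alpha_h=1-b\ka_hh^2$ with $\ka_h$
bounded. Along a subsequence $\ka_h\to\ka$, and $0=h^{-2}E\to b\,\cG(g)$.
\end{proof}

From now on $\ka$ is the Einstein constant of $g_0$ and $\alpha:=1-b\ka h^2$.

\subsubsection*{Step 2: Gauge fixing and approximate solutions}
Let $\delta=-\Div$ act on symmetric tensors, with respect to $g_0$. Its adjoint is
$\delta^*Y=\frac12L_Yg_0$, where we identify $1$-forms and vector fields by
means of $g_0$. In the spirit of DeTurck~\cite{De}, we set
\[
\Gamma:=h^2\delta^*(1+h^2\nabla^*\nabla)^{-1}\delta\in\Psi^0\,,\qquad
\Phi(g,\rho):=\big(E+\Gamma(g-g_0),\ (1+H)\,e\big)\,.
\]
The factor $1+H$ is included to make the linearization elliptic of order zero. It does not cause
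a loss of derivatives, because the eigenvalue equation gives
\begin{equation}\label{He}
(1+H)\,e=n-(2\pi h)^n\sum_j\la_jc(\la_j)
\big[(1+2\la_j)\,u_j^2-2h^2\rho^{-1}|du_j|^2\big]\,.
\end{equation}

Fix an integer $s>\frac n2+2$ and a small ball $\cB$ in $H^s$, centered at
$(g_0,1)$ and independent of $h$. For $f\in C_c^\infty(\RR)$, let
\[
\cK_f(y,y'):=\sum_jf(\la_j)\,u_j(y)\,u_j(y')\,.
\]
The following rough bounds are established in Section~\ref{S.bounds}, where
$\hat\otimes$ denotes the projective tensor product.

\begin{lemma}\label{L.bounds}
The maps $p\mapsto\cK_f\in H^{s+1}\hat\otimes H^{s+1}$ and
$p\mapsto\Phi(p)\in H^s$ are of class $C^2$ on $\cB$. Their derivatives of order at
most two are bounded by $Ch^{-K}$, where the integer $K$ depends only on $n$ and~$s$.
\end{lemma}

\begin{lemma}\label{L.gauge}
If $\cB$ is small enough, every zero of $\Phi$ in $\cB$ is a critical pair.
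\end{lemma}

\begin{proof}
Since $H\geq0$, we have $e=0$. Moreover $E=\delta^*Y$ for some vector field
$Y\in H^{s+1}$, which we may take orthogonal to the Killing fields of $g_0$. By
density and Lemma~\ref{L.bounds}, the identity~\eqref{bianchi} holds for this
pair and this field. Hence
\[
0=\int_M\lan\delta^*Y,L_Yg\ran_g\,dV_g\geq
2\|\delta^*Y\|^2-C\|g-g_0\|_{C^1}\|Y\|_{H^1}^2\,.
\]
By Korn's inequality $\|Y\|_{H^1}\leq C\|\delta^*Y\|$, so $E=0$ if $\cB$ is small.
\end{proof}

The nondegeneracy of $g_0$ is used only through the operator
\[
L:=b\,d\cG_{g_0}+\delta^*\delta\,.
\]

\begin{lemma}\label{L.approx}
The operator $L$ is elliptic, self-adjoint and invertible. For every $l$ there is
a smooth pair $p_h=(g_0,1)+O(h^2)$, polynomial in $h^2$, such that
$\Phi(p_h)=O(h^l)$ in $C^\infty$.
\end{lemma}

\begin{proof}
The operator $d\cG_{g_0}$ is a Hessian at a critical point, so it is symmetric. If
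$k^\perp$ is the restriction of $k$ to $\xi^\perp$, the symbol of $L$ is given by the
quadratic form
\[
\tfrac b2|\xi|^2\big(|k^\perp|^2-(\tr k^\perp)^2\big)+|k\xi|^2\,,
\]
which is nondegenerate for $\xi\neq0$ because $n\neq2$. Suppose that $Lk=0$. The
linearized Bianchi identity $\delta\,d\cG_{g_0}=0$ gives
$\delta\delta^*\delta k=0$, whence $\delta k=0$ and $d\cG_{g_0}k=0$. By
nondegeneracy $k=\delta^*Y$, so $\|k\|^2=\lan\delta k,Y\ran=0$. Thus $L$ is
invertible.

By Lemma~\ref{L.exp}, $h^{-2}\Phi(g,1+h^2w)$ has an expansion in powers of $h^2$
with leading term
\[
\big(b\,\cG(g)+\delta^*\delta(g-g_0),\ U''(1)\,w+e_1(g,1)\big)\,.
\]
This vanishes at $g=g_0$, $w=w_0:=-e_1(g_0,1)/U''(1)$. Its linearization there is
triangular, with diagonal entries $L$ and $U''(1)$, so it is invertible on smooth
sections. We can therefore determine recursively formal series
$g=g_0+h^2g_1+\cdots$ and $w=w_0+h^2w_1+\cdots$ that cancel all the terms of the
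expansion. It suffices to truncate them.
\end{proof}

\subsubsection*{Step 3: The symbol of the linearized equations}
Let $\cD:=d\Phi(p_h)$, acting on $v=(k,\si)$. At a point of $M$, identified with
the origin of $\RR^n$ by an orthonormal frame of~$g_0$, we associate with $v$ the
quantities
\begin{equation}\label{amu}
a:=-k+\tfrac12(\tr k)\,g_0\,,\qquad \mu:=\si+\tfrac12\tr k\,.
\end{equation}
For $\xi\neq0$ consider the quadratic forms
$\Gamma_\xi(v):=|k\xi|^2/(1+|\xi|^2)$ and
\begin{equation}\label{Q}
Q_\xi(v):=|a|^2-\frac{(\tr a)^2}{n-2}
-2\pv\int_{\RR^n}c(|\eta|^2)\,
\frac{\big(a(\eta,\eta+\xi)-|\eta|^2\mu\big)^2}{|\xi|^2+2\eta\cdot\xi}\,d\eta\,.
\end{equation}
We identify them with symmetric matrices acting on $(k,\si)$. The two lemmas below
are proved in Sections~\ref{S.symbol} and~\ref{S.invertible}, respectively.

\begin{lemma}\label{L.symbol}
We have $\cD\in\Psi^0$ and $\cD-\Op_h(\mathsf d)\in h\Psi^0$, where the symbol
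$\mathsf d\in S^0$ is given for $\xi\neq0$ by
\[
\mathsf d(y,\xi)=\begin{pmatrix}I&0\\0&1+|\xi|^2\end{pmatrix}(Q_\xi+\Gamma_\xi)\,.
\]
\end{lemma}

\begin{lemma}\label{L.invertible}
For every $\beta>0$, the matrix $\mathsf d(y,\xi)$ is invertible for
$|\xi|\geq\beta$, with uniformly bounded inverse.
\end{lemma}

\subsubsection*{Step 4: A bound for the inverse}
The symbol $\mathsf d$ degenerates at $\xi=0$, but at low frequencies the operator
$\cD$ is governed by $h^2L$ and $U''(1)$. In Section~\ref{S.inverse} we put the two
regimes together to prove the following.

\begin{proposition}\label{P.inverse}
For small $h$, the operator $\cD$ is invertible on $H^s$ and
$\|\cD^{-1}\|_{H^s\to H^s}\leq Ch^{-s-2}$.
\end{proposition}

The constant here depends on the order $l$ of the approximate solution, but the
exponent does not.

\subsubsection*{Step 5: The minimal embedding}
Take $s>\frac n2+m+2$ and $l:=K+2s+6$. On the ball of radius $h^{K+s+3}$ in $H^s$,
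consider the map
\[
v\mapsto v-\cD^{-1}\Phi(p_h+v)\,.
\]
By Lemma~\ref{L.bounds} and Proposition~\ref{P.inverse}, its derivative has norm at
most $Ch$, and it moves the origin by at most $Ch^{K+s+4}$. It therefore has a fixed
point when $h$ is small. By Lemma~\ref{L.gauge}, we obtain a critical pair
$p=(g,\rho)$ with
\begin{equation}\label{close}
\|p-p_h\|_{H^s}\leq h^{K+s+3}\,.
\end{equation}
In particular $\|g-g_0\|_{C^m}\leq Ch^2$, and the map $x$ in~\eqref{x} is a minimal
immersion of class $H^{s+1}\subset C^{m+3}$.

Let us show that $x$ is injective. With $\cK:=(2\pi h)^n\cK_c$ we have
\[
|x(y)-x(y')|^2=\cK(y,y)+\cK(y',y')-2\cK(y,y')\,.
\]
By~\eqref{close} and Lemma~\ref{L.bounds}, the functions $\cK$ and
$h^2d_yd_{y'}\cK$ differ uniformly by $O(h)$ from those of the smooth pair $p_h$. To
the latter we apply the functional calculus. Let
\[
\gamma(r):=\int_{\RR^n}e^{ir\xi_1}c(|\xi|^2)\,d\xi\,,
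\]
so that $\gamma(r)<\gamma(0)$ for $r>0$ and $\gamma(\infty)=0$. We get
\[
\cK(y,y')=\gamma\big(\dist(y,y')/h\big)+o(1)
\]
uniformly in $y,y'$. By~\eqref{norm}, we also get $h^2d_yd_{y'}\cK=g_0+o(1)$ in local
coordinates when $\dist(y,y')=o(h)$.

Suppose that $x(y_h)=x(y_h')$ with $y_h\neq y_h'$ along a sequence $h\to0$. We may
assume that $r_h:=\dist(y_h,y_h')/h$ has a limit $r\in[0,\infty]$. If $r>0$, then
$|x(y_h)-x(y_h')|^2$ tends to $2(\gamma(0)-\gamma(r))>0$. If $r=0$, integrating
$d_yd_{y'}\cK$ in both variables along the geodesic from $y_h$ to $y_h'$ gives
$|x(y_h)-x(y_h')|^2=(1+o(1))\,r_h^2>0$. Both cases are contradictory, so $x$ is an
embedding for small $h$.

The image $\Sigma$ of $h\alpha^{-1/2}x$ is a $C^{m+3}$ minimal submanifold of an
ellipsoid, so it is real analytic~\cite{Mo}. We can then approximate
$h\alpha^{-1/2}x:M\to\Sigma$ in $C^{m+1}$ by a smooth diffeomorphism onto $\Sigma$.
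This is a smooth minimal embedding whose induced metric is as $C^m$-close to $g$ as
we like. Taking $h$ small enough completes the proof of Theorem~\ref{T.main}.

\section{Proof of Lemma~\ref{L.exp}}\label{S.exp}

The quantities $P$ and $W$ are restrictions to the diagonal of kernels of
compactly supported functions of $H$ and of their derivatives. By the functional
calculus they have expansions in powers of $h$ with local coefficients, and hence so do
$E$ and $e$. Integrating~\eqref{first} along segments of pairs, we see that the
coefficients of $(E,e)$ are the $L^2$ gradients of the corresponding coefficients of
$\cL$. It remains to identify these.

The operator $-\rho^{-1}\Delta_g$ is of Laplace type for the metric $\rho g$. For
such an operator, $(2\pi h)^n\Tr F(H)$ has an expansion in powers of $h^2$. The
coefficient of $h^{2j}$ is the $j$th heat invariant times a constant that depends only
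on $F$, $n$ and $j$~\cite{CC,EGV}. The first coefficient is
\[
\int_{\RR^n}F(|\xi|^2)\,d\xi\,\int_M\rho^{n/2}\,dV_g=-2\int_M\rho^{n/2}\,dV_g\,,
\]
where we have integrated by parts and used~\eqref{norm}. The second is the integral of
an expression with two derivatives of $(g,\rho)$ in total. For $\rho=1$ it equals
\[
-\frac16\int_{\RR^n}F'(|\xi|^2)\,d\xi\,\int_M\Scal_g\,dV_g=-b\int_M\Scal_g\,dV_g\,.
\]
Since $\alpha=1-b\ka h^2$, we conclude that
\[
\cL\sim\int_MU(\rho)\,dV_g+h^2\cL_1(g,\rho)+\cdots\,,\qquad
\cL_1(g,1)=-b\int_M\big(\Scal_g-(n-2)\ka\big)\,dV_g\,.
\]
The gradient of the first term is $(\frac12U(\rho)g,U'(\rho))$ and that of
$\cL_1(\cdot,1)$ is $b\,\cG$. The lemma follows.

\section{Proof of Lemma~\ref{L.bounds}}\label{S.bounds}

We write $H$ in divergence form with respect to $g_0$:
\[
H=\omega^{-1}\cA\,,\qquad \cA:=-h^2\Div(A\,d\,\cdot\,)\,,\qquad
A:=g^{-1}\frac{dV_g}{dV_{g_0}}\,,\qquad \omega:=\rho\,\frac{dV_g}{dV_{g_0}}\,.
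\]
The coefficients $A,\omega\in H^s$ depend smoothly on $p\in\cB$, and multiplication
by them is bounded on $H^t$ for $|t|\leq s$. In this section, ``polynomially
bounded'' means bounded by $Ch^{-K}$ on $\cB$, for some $K$ depending on $n$ and $s$.

For nonreal $z$ in a bounded set, $R(z):=(\cA-z\omega)^{-1}$ has norm at most
$C|\operatorname{Im}z|^{-1}$ on $L^2$. The energy estimate and elliptic regularity
for divergence form operators with $H^s$ coefficients give
\[
\|R(z)\|_{H^{t-1}\to H^{t+1}}\leq C\,(h\,|\operatorname{Im}z|)^{-K}
\]
for integers $0\leq t\leq s$. By duality the same holds for $-s\leq t\leq0$. Since
\begin{equation}\label{Rdot}
\dot R=-R\,(\dot\cA-z\dot\omega)\,R\,,
\end{equation}
the resolvent is smooth in $p$ between these spaces, and its first two derivatives obey
bounds of the same kind. The operator with kernel $\cK_f$ with respect to $dV_{g_0}$ is
\begin{equation}\label{HS}
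T_f:=f(H)\,\omega^{-1}=\frac1\pi\int_{\mathbb C}\bar\pd\tilde f(z)\,R(z)\,
d\operatorname{Re}z\,d\operatorname{Im}z\,,
\end{equation}
where $\tilde f$ is a compactly supported almost analytic extension of
$f$~\cite[Chapter 8]{DS}. Hence $T_f:H^{t-1}\to H^{t+1}$ is $C^2$ in $p$ for
$|t|\leq s$, and is polynomially bounded together with two derivatives.

Take $\psi\in C_c^\infty(\RR)$ equal to $1$ near the support of $f$. Then
$T_f=(T_\psi\omega)^jT_f$ for every $j$, and each factor gains two derivatives. Choosing $j$
large, we group the factors as $T_f=S_1S_2S_3$ with
\[
S_3:H^{-s-1}\to L^2\,,\qquad S_2=(T_\psi\omega)^n:L^2\to L^2\,,\qquad
S_1:L^2\to H^{s+1}\,.
\]
The inclusion $H^2\subset L^2$ belongs to the Schatten class of exponent $n$, so
$S_2$ is of trace class. Therefore $T_f$ is a $C^2$ function of $p$ with values in the
trace class operators $H^{-s-1}\to H^{s+1}$, that is, in
$H^{s+1}\hat\otimes H^{s+1}$, with polynomial bounds.

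Let $D$ and $D'$ each be either the identity or $h$ times a smooth vector field. As $H^s$
is an algebra, $u\otimes u'\mapsto Du\,D'u'$ is bounded from
$H^{s+1}\hat\otimes H^{s+1}$ to $H^s$. The same conclusions thus hold for the functions
\begin{equation}\label{Z}
Z:=(2\pi h)^n\sum_jf(\la_j)\,Du_j\,D'u_j\in H^s\,.
\end{equation}
By~\eqref{Ee} and~\eqref{He}, the components of $E$ and $(1+H)e$ are linear
combinations of $1$ and of functions of the form~\eqref{Z}, whose coefficients are smooth
functions of $(y,g,\rho)$. Since $\Gamma$ is uniformly bounded on $H^s$, the lemma is
proved.

\section{Proof of Lemma~\ref{L.symbol}}\label{S.symbol}

Let $f[\la,\la']:=(f(\la)-f(\la'))/(\la-\la')$, extended smoothly to the diagonal,
and let $\la f$ denote the function $\la\mapsto\la f(\la)$. From~\eqref{Rdot}
and~\eqref{HS}, the derivative of~\eqref{Z} at the smooth pair $p_h$ is
\begin{multline}\label{Zdot}
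\dot Z=(2\pi h)^n\sum_{i,j}Du_i\,D'u_j\\
\times\int_M\Big(f[\la_i,\la_j]\,h^2\dot A(du_i,du_j)
-(\la f)[\la_i,\la_j]\,\dot\omega\,u_iu_j\Big)\,dV_{g_0}\,.
\end{multline}
Here $\dot A$ and $\dot\omega$ are pointwise linear in $v$. Up to errors $O(h^2)$,
they are the quantities $a$ and $\mu$ of~\eqref{amu}.

We claim that $v\mapsto\dot Z$ belongs to $\Psi^0$. With $\psi$ as in
Section~\ref{S.bounds},
\[
f[\la,\la']=\psi(\la)\,f[\la,\la']+\psi(\la')\,(1-\psi(\la))\,f[\la,\la']\,.
\]
Each summand has compact support in one variable and is a symbol of order $-1$ in the
other. Expanding in a Fourier series in the former variable, we write it as a
series of products of a function $\varphi\in C_c^\infty$ of one variable and a symbol
$q\in S^{-1}$ of the other. The seminorms of the functions $\varphi$ grow polynomially
along the series, and those of the symbols $q$ decay rapidly. The same applies to $\la f$.
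Hence~\eqref{Zdot} is a rapidly convergent sum of operators, acting on the components of
$\dot A$ and $\dot\omega$, with kernels of the form
\[
(2\pi h)^nK_1(y,y')\,K_2(y,y')\,.
\]
Here $K_1$ and $K_2$ are the kernels of $\varphi(H)\omega^{-1}$ and $q(H)\omega^{-1}$,
composed with at most one semiclassical derivative on each side. They are therefore
kernels of operators in $\Psi^{-\infty}$ and $\Psi^0$, respectively. Off the diagonal
both are $O(h^\infty)$. If $t_1$ and $t_2$ are their symbols in a chart, then
$(2\pi h)^nK_1K_2$ is the kernel of the operator with symbol
\[
\int_{\RR^n}t_1(y,\eta)\,t_2(y,\xi-\eta)\,d\eta\,,
\]
which is in $S^0$ because $t_1$ is a Schwartz function of $\eta$. This proves the claim,
and so $\cD\in\Psi^0$.

The last formula also gives the principal symbols. We sum the series, change $\eta$ to
$-\eta$, and put $\eta':=\eta+\xi$. With all the divided differences evaluated at
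$(|\eta|^2,|\eta'|^2)$, the symbols of $\dot P$ and $\dot W$ are
\begin{align*}
\hat P&=\int\eta\otimes\eta'\,\big(c[\cdot,\cdot]\,a(\eta,\eta')
-(\la c)[\cdot,\cdot]\,\mu\big)\,d\eta\,,\\
\hat W&=\int\big((\la c)[\cdot,\cdot]\,a(\eta,\eta')
-(\la^2c)[\cdot,\cdot]\,\mu\big)\,d\eta\,.
\end{align*}
At $p_h$ we have $P-\alpha g=O(h^2)$ and $W-n=O(h^2)$, by Lemma~\ref{L.exp}. It then
follows from~\eqref{Ee} that the symbol of $(\dot E,\dot e)$, applied to $v$ and paired
with a second vector $\tilde v$, is
\[
\lan\hat P-k,\tilde a\ran-\hat W\tilde\mu\,.
\]
Since $-\lan k,\tilde a\ran=\lan a,\tilde a\ran-\tr a\,\tr\tilde a/(n-2)$, this is a
symmetric bilinear form. The involution $\eta\mapsto-\eta'$ preserves $a(\eta,\eta')$
and exchanges $|\eta|$ with $|\eta'|$. For any polynomial $G$ invariant under it,
\[
\int G\,f[|\eta|^2,|\eta'|^2]\,d\eta
=-2\pv\int\frac{G\,f(|\eta|^2)}{|\xi|^2+2\eta\cdot\xi}\,d\eta\,.
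\]
Applying this with $f=c$, $\la c$ and $\la^2c$, we recognize the form $Q_\xi$
of~\eqref{Q}.

Finally, the principal symbol of $\Gamma$ is $\Gamma_\xi$. The derivative of $(1+H)e$ is
$(1+H)\dot e+\dot He$, and $v\mapsto\dot He$ lies in $h\Psi^1$. Hence the second row of
the principal symbol is multiplied by $1+|\xi|^2$, as stated.

\section{Proof of Lemma~\ref{L.invertible}}\label{S.invertible}

We start with the two inequalities mentioned in the Introduction. For an integer
$d\geq3$, let $\EE_d$ denote the average over $\zeta\in(-1,1)$ with respect to the
weight $(1-\zeta^2)^{(d-3)/2}$. This is the distribution of a coordinate on the unit
sphere of $\RR^d$. Put
\[
J_d(t):=\pv\EE_d\frac1{t-\zeta}=t\,\pv\EE_d\frac1{t^2-\zeta^2}\,.
\]

\begin{lemma}\label{L.hilbert}
For all $t>0$ with $t\neq1$,
\[
J_d(t)>\frac t{t^2+\frac1{d-2}}\quad\text{if }d\geq3\,,\qquad
J_d(t)<(d-2)\,t\quad\text{if }d\geq5\,.
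\]
\end{lemma}

\begin{proof}
For $t>1$ the first inequality is clear, since $J_d(t)>1/t$. The second follows from
\[
\frac{J_d(t)}t<\EE_d\frac1{1-\zeta^2}=\frac{d-2}{d-3}\,.
\]

For $z\notin[-1,1]$, the $\zeta$-derivative of $(1-\zeta^2)^{(d-1)/2}/(z-\zeta)$ has zero
integral over $(-1,1)$. This says that $y(z)=\EE_d(z-\zeta)^{-1}$ satisfies
\[
\cM y:=(1-z^2)\,y'+(d-3)\,z\,y=d-2\,.
\]
The function $y$ extends analytically across $(-1,1)$ from above, with real part $J_d$.
Hence $\cM J_d=d-2$ on $[0,1)$, and $J_d(0)=0$. Now
\[
\cM y=(1-t^2)^{(d-1)/2}\big((1-t^2)^{-(d-3)/2}y\big)'\,,
\]
so $y(0)=0$ and $\cM y>0$ on $(0,1)$ imply $y>0$ on $(0,1)$. Both inequalities then
follow from the identities
\[
\cM\Big(\frac t{t^2+\theta}\Big)=d-2-\frac{\big(3-(d-4)\theta\big)\,t^2}{(t^2+\theta)^2}\,,
\qquad
\cM\big((d-2)t\big)=(d-2)\big(1+(d-4)t^2\big)\,,
\]
where $\theta:=1/(d-2)$, so that $(d-4)\theta<1$.
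\end{proof}

Fix $\xi\neq0$. Let us first check that the \emph{gauge vectors}
$v=(\xi\otimes X+X\otimes\xi,0)$ lie in the kernel of $Q_\xi$. For such a vector,
\[
a(\eta,\eta+\xi)-|\eta|^2\mu=-(X\cdot\eta)\,\big(|\xi|^2+2\eta\cdot\xi\big)\,.
\]
By~\eqref{norm}, its pairing with any $\tilde v$ is therefore
\[
-2\tilde a(X,\xi)+2\int c(|\eta|^2)\,(X\cdot\eta)
\big(\tilde a(\eta,\eta+\xi)-|\eta|^2\tilde\mu\big)\,d\eta=0\,.
\]
Thus $Q_\xi$ depends only on $(k^\perp,\si)$. On the other hand, $\Gamma_\xi$ vanishes
when $k\xi=0$ and is positive definite on the gauge vectors. So $Q_\xi+\Gamma_\xi$ is block
diagonal, and it is nondegenerate as soon as $Q_\xi$ is nondegenerate modulo gauge vectors.

Adding a gauge vector to $v$ changes $a\xi$ by $-|\xi|^2X$, so each class has a unique
representative with $a\xi=0$. For it we write $a=a^\circ+\tau\Pi$, where $\Pi$ is the
metric of $\xi^\perp$ and $a^\circ$ is traceless. In terms of the original variables,
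$-a^\circ$ is the traceless part of $k^\perp$ and
\[
\tau=\frac{n-2}{n-1}\tr k^\perp\,,\qquad\mu=\si+\tr k^\perp\,.
\]
Hence $(a^\circ,\tau,\mu)$ are linear coordinates on the quotient.

In~\eqref{Q} we use the coordinates
$\eta=r\big(\zeta\,\xi/|\xi|+(1-\zeta^2)^{1/2}\phi\big)$, with $\phi$ a unit vector in
$\xi^\perp$, and we set $t:=|\xi|/(2r)$. The denominator becomes $4r^2t(t+\zeta)$, and
\[
a(\eta,\eta+\xi)-|\eta|^2\mu=r^2\big[(1-\zeta^2)\big(a^\circ(\phi,\phi)+\tau\big)-\mu\big]\,.
\]
The averages of $a^\circ(\phi,\phi)$ and of its square over $\phi$ are $0$ and
$2|a^\circ|^2/(n^2-1)$. Let $\nu$ be the probability measure proportional to
$c(r^2)\,r^{n+1}\,dr$, and let
\[
I_j(t):=\pv\EE_n\frac{(1-\zeta^2)^j}{t^2-\zeta^2}\,.
\]
The principal value can be taken inside the integral in $r$, since truncated Hilbert
transforms are dominated by the maximal one, which is locally integrable. Using~\eqref{norm}, we arrive at
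\begin{multline}\label{Qshell}
Q_\xi=\int\bigg\{\Big(1-\frac{nI_2}{n^2-1}\Big)|a^\circ|^2\\
-\frac n2\bigg[\Big(I_2+\frac{2(n-1)}{n(n-2)}\Big)\tau^2-2I_1\tau\mu+I_0\mu^2\bigg]\bigg\}\,d\nu(r)\,.
\end{multline}

Since $\EE_n(1-\zeta^2)^2=(n^2-1)/(n(n+2))$, the coefficient of $|a^\circ|^2$ equals
\[
1-\frac{J_{n+4}(t)}{(n+2)\,t}\,,
\]
which is positive by Lemma~\ref{L.hilbert}. For the form in square brackets, the identity
$1-\zeta^2=(1-t^2)+(t^2-\zeta^2)$ gives
\[
I_1=(1-t^2)I_0+1\,,\qquad I_2=(1-t^2)I_1+\frac{n-1}n\,.
\]
Its determinant is therefore
\[
I_0\Big(I_2+\frac{2(n-1)}{n(n-2)}\Big)-I_1^2=\Big(t^2+\frac1{n-2}\Big)I_0-1\,.
\]
As $I_0=J_n(t)/t$, Lemma~\ref{L.hilbert} shows that $I_0$ and this determinant are both
positive. The integrand in~\eqref{Qshell} is thus positive definite in $a^\circ$ and
negative definite in $(\tau,\mu)$ for almost every $r$, and these properties survive the
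integration. Hence $\mathsf d(y,\xi)$ is invertible for all $\xi\neq0$.

It remains to consider large $\xi$. We have $I_j=O(t^{-2})$ and $I_0=t^{-2}+O(t^{-4})$.
So the entries of $Q_\xi$ that involve $\si$ are $O(|\xi|^{-2})$, and the
$\si\si$ entry is
\[
-2n|\xi|^{-2}\int r^2\,d\nu+O(|\xi|^{-4})\,.
\]
Consequently $\mathsf d$ differs by $O(|\xi|^{-2})$ from a bounded, block lower triangular
matrix. Its diagonal blocks are the nondegenerate form
\[
|a^\circ|^2-\frac{n-1}{n-2}\,\tau^2+\frac{|k\xi|^2}{|\xi|^2}
\]
in $k$, which is homogeneous of degree zero in $\xi$, and the constant
$-2n\int r^2\,d\nu\neq0$. This gives the uniform bound for the inverse.

\section{Proof of Proposition~\ref{P.inverse}}\label{S.inverse}

We first describe $\cD$ at low frequencies. Let $v$ be a fixed smooth section. By
Lemma~\ref{L.bounds}, the second derivative of $\theta\mapsto\Phi(p_h+\theta v)$ is
polynomially bounded in each Sobolev norm. Taking difference quotients with $\theta$ a
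high power of $h$, we see that the expansion of Lemma~\ref{L.exp} can be differentiated.
Since $p_h=(g_0,1)+O(h^2)$ and $U(1)=U'(1)=0$, this yields
\begin{equation}\label{low}
\cD v=\cD_0v+O(h^4)\ \text{ in }C^\infty\,,\qquad
\cD_0=\begin{pmatrix}h^2L&h^2B_1\\h^2B_2&U''(1)+h^2B_3\end{pmatrix},
\end{equation}
where the $B_j$ are differential operators of order at most two, independent of $h$.

We claim that, for every integer $t$,
\begin{equation}\label{taylor}
\|\cD-\cD_0\|_{H^{t+3}\to H^t}\leq Ch^3\,.
\end{equation}
Indeed, by Taylor's formula the full symbol of $\cD\in\Psi^0$ in a chart is
\[
\sum_{|\iota|\leq2}d_\iota(y;h)\,\xi^\iota+\sum_{|\iota|=3}r_\iota(y,\xi;h)\,\xi^\iota\,,
\]
where all the derivatives of $d_\iota$ and $r_\iota$ are uniformly bounded. By the
Calder\'on--Vaillancourt theorem, the second sum defines an operator of norm $O(h^3)$ from
$H^{t+3}$ to $H^t$. The first sum defines a differential operator of order two. Applying it
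to functions that are locally polynomials of degree at most two, and using~\eqref{low},
we find that its coefficients differ from those of $\cD_0$ by $O(h^3)$ in $C^\infty$.
This proves~\eqref{taylor}.

Let $\chi\in C_c^\infty((-2,2))$ be equal to $1$ on $[0,1]$, with $0\leq\chi\leq1$, and let
$\beta>0$ be a small constant to be fixed. For $h<\beta$ we split
\[
v=v'+v''\,,\qquad v':=\chi\big(h^2\nabla^*\nabla/\beta^2\big)\,v\,.
\]
By Lemmas~\ref{L.symbol} and~\ref{L.invertible}, $\cD$ is uniformly elliptic on
$\{|\xi|\geq\beta/2\}$. A microlocal parametrix then gives, for every $t$ and $j$,
\begin{equation}\label{high}
\|v''\|_{H^t}\leq C_{\beta}\big(\|\cD v\|_{H^t}+h^j\|v\|_{H^t}\big)\,,
\end{equation}
where $C_\beta$ depends also on $t$ and $j$. Since $\cD$ is uniformly bounded on $L^2$, it
follows that
\begin{equation}\label{Dv}
\|\cD v'\|\leq C_\beta\big(\|\cD v\|+h^3\|v\|\big)\,.
\end{equation}

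Write $v'=(k,\si)$. In the next few lines $C$ is independent of $\beta$. Spectral
localization gives
\[
\|v'\|_{H^3}\leq C\beta h^{-1}\|v'\|_{H^2}\,,\qquad
\|\si\|_{H^2}\leq C\beta^2h^{-2}\|\si\|\,.
\]
From~\eqref{taylor} with $t=0$ and the second row of $\cD_0$, we obtain
\[
\|\si\|\leq C\|\cD v'\|+Ch^2\|v'\|_{H^2}\,,\quad\text{so}\quad
\|\si\|_{H^2}\leq Ch^{-2}\|\cD v'\|+C\beta^2\|v'\|_{H^2}\,.
\]
From the first row and the invertibility of $L$,
\[
\|k\|_{H^2}\leq Ch^{-2}\|\cD v'\|+C\|\si\|_{H^2}+C\beta\|v'\|_{H^2}\,.
\]
We now fix $\beta$ so small that the terms containing $\|v'\|_{H^2}$ can be absorbed. Then
$\|v'\|_{H^2}\leq Ch^{-2}\|\cD v'\|$. Together with~\eqref{high} and~\eqref{Dv}, this gives
$\|v\|\leq Ch^{-2}\|\cD v\|+Ch\|v\|$. Hence, for small $h$,
\begin{equation}\label{L2}
\|v\|\leq Ch^{-2}\|\cD v\|\,.
\end{equation}

The same argument applies to the adjoint $\cD^*$. Its principal symbol is the transpose of
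$\mathsf d$, the operator $\cD_0^*$ has the form~\eqref{low} because $L^*=L$, and the case
$t=-3$ of~\eqref{taylor} gives $\|\cD^*-\cD_0^*\|_{H^3\to L^2}\leq Ch^3$. Therefore $\cD$ is
invertible on $L^2$. For each small $h$ it is an elliptic operator of order zero in the
classical sense, so it is also invertible on $H^s$. Finally, \eqref{high} and~\eqref{L2}
yield
\[
\|v\|_{H^s}\leq\|v''\|_{H^s}+Ch^{-s}\|v\|\leq Ch^{-s-2}\|\cD v\|_{H^s}+Ch\|v\|_{H^s}\,,
\]
and the proposition follows.

\section{Proof of Theorem~\ref{T.hyp}}\label{S.hyp}

In all the cases of the statement, $g_0$ is Einstein with $\ka<0$. We only have to check that
it is nondegenerate, for which we recall the standard argument~\cite[Chapter 12]{Be}. Let
$k$ be in the kernel of the linearization of $\Ric_g-\ka g$. The operator
$\nabla^*\nabla-\ka$ is invertible on $1$-forms, so after subtracting a Lie derivative of
$g_0$ we may assume that $\delta k+\frac12d\tr k=0$. The linearized equation then reads
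\begin{equation}\label{lich}
\nabla^*\nabla k=2\mathring Rk\,,
\end{equation}
where $\mathring R$ is the usual action of the curvature on symmetric tensors. Its trace is
$\nabla^*\nabla\tr k=2\ka\tr k$, so $\tr k=0$ and $\delta k=0$.

Koiso~\cite{Ko} proved that, on a closed Einstein manifold of dimension $n\geq3$,
Equation~\eqref{lich} has no nonzero traceless and divergence-free solutions if the sectional
curvature is negative. He proved the same when the metric is locally symmetric of noncompact
type without two-dimensional local factors. Thus $k=0$, and Theorem~\ref{T.main} applies. In the
hyperbolic case this is immediate: there $\mathring Rk=k$, and integration by parts gives
\[
0\leq\frac12\int_M\sum_{i,j,l}(\nabla_ik_{jl}-\nabla_jk_{il})^2
=\int_M\big(|\nabla k|^2-n|k|^2\big)=(2-n)\int_M|k|^2\,.
\]
The assertion about sectional curvatures follows by applying Theorem~\ref{T.main} with
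$m=2$ and a sufficiently small~$\ep$.

\end{document}
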